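\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\HW}{HW}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\trdeg}{trdeg}

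\title[Zeta functions determine Dwork hypersurfaces]{Zeta functions, unit roots and a Torelli theorem for Dwork hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Period integrals compute the Hasse-Witt invariants and unit roots of Calabi-Yau hypersurfaces. We prove a theorem in the opposite direction: in every odd dimension at least three, a Dwork hypersurface is determined by its zeta function, with finitely many exceptions among parameters of bounded degree over $\Q$. No condition is imposed on the primes of bad reduction. For hypersurfaces with strongly irreducible Galois representation, bounded degree over $\Q^{ab}$ is enough. As a consequence, the uniform open image theorem of Cadoret and Tamagawa extends from the Dwork pencil to all of its powers. The proof combines unit roots, the Frobenius matrices linking Galois conjugate fibres, and functional transcendence of periods.
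\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dwork discovered that the variation of zeta functions in a family of hypersurfaces is governed by the Picard-Fuchs equation \cite{Dwork}. Candelas, de la Ossa and Rodriguez-Villegas made this explicit for the quintic \cite{COR}. Huang, Lian, Yau and Yu expressed Hasse-Witt matrices and unit roots through periods for hypersurfaces in toric and flag varieties \cite{HLYY}, and Beukers and Vlasenko developed a general theory for Laurent polynomials \cite{BV}. All these results pass from a hypersurface to its zeta function. Here we ask whether one can go back.

We study the Dwork family of degree $N$, written as
\begin{equation}
Y_t\colon\quad t\,x_1^N+x_2^N+\cdots+x_N^N=x_1\cdots x_N,
\qquad t\in U=\PP^1\setminus\{0,N^{-N},\infty\}.
\end{equation}
Rescaling $x_1$ gives the usual equation $\sum x_i^N=N\psi\prod x_i$ with $t=(N\psi)^{-N}$. When $N=3$, the zeta function only sees an isogeny class, and Hecke correspondences produce infinitely many coincidences. In higher weight, a coincidence between two fibres is an unlikely intersection in the sense of Zilber and Pink \cite{BKU}, so one expects only finitely many. We prove this for parameters of bounded degree. Throughout the paper
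\[
N=2r+1\geq 5,\qquad w=\dim Y_t=2r-1 .
\]

\subsection{Period integrals}\label{periods}
We use the following standard facts; see \cite[\S1]{HSBT} and \cite{KatzDwork}.
\begin{enumerate}
\item The group $A=\{\zeta\in\mu_N^N:\prod\zeta_i=1\}$ acts on $Y_t$. Let $\HH$ be the $A$-invariant part of the middle de Rham cohomology over $U$, and let $V_{t,\ell}$ be the invariant part of $H^w(Y_{t,\Qb},\Q_\ell)$. They are symplectic of rank $2r$, with all Hodge numbers equal to $1$. The rest of the middle cohomology has $h^{0,w}=0$. For $N=5$, $V_{t,\ell}$ is the third cohomology of the mirror quintic.
\item Put $G=\Sp_{2r}$, with Lie algebra $\fg$ and flag variety $\BB$. Then $\dim G=2r^2+r$ and $\dim\BB=r^2$. The Hodge filtration $F_t$ is a complete symplectic flag in $\HH_t$.
\item The monodromy is Zariski dense in $G$. The local monodromy is regular unipotent at $t=0$, a transvection at the conifold point $t=N^{-N}$, and of finite order at the Fermat point $t=\infty$.
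\item Put $\theta=t\,d/dt$. The residue form $\omega$, which spans $F^w$, is killed by
\[
\mathcal L=\theta^{N-1}-N^Nt\prod_{j=1}^{N-1}(\theta+j/N).
\]
A basis of its periods near $t=0$ is given by the components of
\begin{equation}\label{Pi}
\Pi(t)=\sum_{k\geq0}\frac{\prod_{j=1}^{Nk}(N\epsilon+j)}{\prod_{j=1}^k(\epsilon+j)^N}\,t^{k+\epsilon}\in\CC[\epsilon]/(\epsilon^{N-1}).
\end{equation}
\end{enumerate}

\subsection{Hasse-Witt invariant}
In characteristic $p$, Frobenius acts on $H^w(Y_t,\OO)$ through the truncated period \cite{Katz72,HLYY}
\begin{equation}\label{HW}
\HW_p(t)=\sum_{Nk\leq p-1}\frac{(Nk)!}{k!^N}\,t^k .
\end{equation}
This also holds for singular fibres. We work at a single prime:
\[
p=11\ \text{ if }N=5,\qquad p=\text{the least prime factor of }N-2\ \text{ if }N\geq7 .
\]
In both cases $p\nmid 2N$. In the second case $\HW_p=1$.

\subsection{Statement of the theorems}
\begin{thm}\label{main}
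Let $N\geq5$ be odd and let $d\geq1$. There are only finitely many pairs $t\neq t'$ in $U(\Qb)$, of degree at most $d$ over $\Q$, with the following property: over some number field containing $t$ and $t'$, the hypersurfaces $Y_t$ and $Y_{t'}$ have the same number of points modulo almost every prime.
\end{thm}

Call $t$ and $t'$ \emph{isogenous} if $V_{t,\ell}$ and $V_{t',\ell}$ have isomorphic semisimplifications on an open subgroup of $\Gal(\Qb/\Q)$. This does not depend on $\ell$, since the Frobenius traces are determined by point counts on $Y_t/A$. Call $t$ \emph{simple} if $V_{t,p}$ is absolutely irreducible on every open subgroup. Theorem \ref{main} follows from a statement in which the degree over $\Q$ is unbounded.

\begin{thm}\label{abelian}
Let $N\geq5$ be odd and let $d\geq1$. Among the simple parameters of degree at most $d$ over $\Q^{ab}$, there are only finitely many isogenous pairs $t\neq t'$.
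\end{thm}

\begin{cor}\label{open}
For every $d$ and every prime $\ell$ there is a finite set $\Sigma$ with the following property. For any $m$ and any distinct $t_1,\dots,t_m\in U(\Qb)\setminus\Sigma$ of degree at most $d$ over $\Q$, the Galois image on $\bigoplus_j V_{t_j,\ell}$ is open in the group of $m$-tuples in $\GSp_{2r}(\Q_\ell)$ with a common multiplier.
\end{cor}

\begin{rem}
For $m=1$, Corollary \ref{open} is a case of the theorem of Cadoret and Tamagawa \cite{CT}, which we use as an input. Over bases of higher dimension, the sparsity of points with small Galois image is a conjecture of Cadoret \cite{Cadoret}. On $U^m$, the corollary confines such points of bounded degree to finitely many divisors. Usui proved a generic Torelli theorem for the integral Hodge structure of the mirror quintic \cite{Usui}; it does not concern isogenies. Unlikely isogenies have been studied mainly on curves in Shimura varieties; see \cite{Papas} and its references. We know of no earlier result like Theorem \ref{main} for a Calabi-Yau pencil.
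\end{rem}

\begin{rem}
The comparison of a $p$-adic period map with the centralizer of Frobenius comes from Lawrence and Venkatesh \cite{LV}, as does the gain from Galois conjugate points. Betts and Stix extended it to bad reduction \cite{BS}. In those works the Galois representation ranges over a finite set, up to semisimplification. Here both representations vary and may approach the cusps. Our use of Frobenius iterates follows Buium \cite{Buium}, and the use of nearby conjugates of a ramified point follows Coleman \cite{Coleman}; see also \cite{DP}.
\end{rem}

\begin{rem}
The proof does not compute the exceptional pairs. We do not treat even $N$, and we do not prove the expected finiteness over all of $\Qb$. The obstacle to the latter is points of unbounded degree over $\Q_p^{ab}$.
\end{rem}

\section{Relations among period integrals}

We first show that the family has no analogue of Hecke correspondences.

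\begin{lem}\label{nohecke}
Let $B$ be a smooth connected projective complex curve with nonconstant maps $x,y\colon B\to\PP^1$. If the connections $x^*\HH$ and $y^*\HH$ are isomorphic on a dense Zariski open subset, then $x=y$.
\end{lem}
\begin{proof}
The two local systems are irreducible, so the isomorphism preserves the Hodge filtrations \cite[1.13]{Deligne}. Choose $b\in B$ with $x(b)=0$. The monodromy at $b$ is regular unipotent, so $y(b)=0$ as well. Near $b$ we obtain $M\,\Pi(x)=\lambda\,\Pi(y)$, where $M$ is a constant linear map and $\lambda$ is meromorphic.

Put $a=\operatorname{ord}_b(y)/\operatorname{ord}_b(x)$. Compatibility with monodromy gives $M\circ\epsilon=a\epsilon\circ M$. Hence $M$ sends $h(\epsilon)$ to $M(1)h(a\epsilon)$. Let $f(t)=\kappa t+O(t^2)$ be the coefficient of $\epsilon^2$ in $\log\Pi(t)$. Then $f(y)-a^2f(x)$ is constant, and it vanishes at $b$. If $\kappa\neq0$, comparing orders gives $a=1$, and then $x=y$.

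Put $u_j=N/j-1$ for $1\leq j<N$. The coefficient of $t^{1+\epsilon}$ in \eqref{Pi} is
\[
N!\prod_j\Bigl(1+\frac{u_j\epsilon}{1+\epsilon}\Bigr).
\]
Thus $\kappa=N!\,(\sum_{i<j}u_iu_j-\sum_ju_j)$. Since $u_2u_{N-2}=1$ and $N\geq5$, both $u_1$ and $u'=\sum_{j\geq2}u_j$ exceed $2$. So $\kappa/N!\geq u_1u'-u_1-u'>0$.
\end{proof}

The next result is a case of the Ax-Schanuel theorem \cite{BT,BCFN}. We include the proof, which follows \cite{Ax,BCFN}. Let $C$ be a field isomorphic to $\CC$. Fix a symplectic frame of $\HH$ over $U$, and write the equation for horizontal frames as $dZ=\Lambda(t)Z\,dt$.

\begin{prop}\label{AS}
Let $t_1,\dots,t_k\in C[[u]]$ be distinct and nonconstant, with $t_j(0)\in U$. Let $Z_j\in G(C[[u]])$ be horizontal along $t_j$. Then the period flags $Z_j^{-1}F_{t_j}\in\BB$ generate a field of transcendence degree greater than $k(r^2-1)$ over $C$.
\end{prop}
\begin{proof}
Suppose not, and let $K=C(t_j,Z_j:1\leq j\leq k)$. The point $t_j$ and its period flag determine $Z_j$ up to a Borel subgroup. Hence $\trdeg_CK\leq k\dim G$. The forms
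\[
\Omega_j=Z_j^{-1}dZ_j-Z_j^{-1}\Lambda(t_j)Z_j\,dt_j
\]
define a $K$-linear map $\Omega\colon\Der(K/C)\to\fg^k\otimes K$. After extension of scalars to $C((u))$ it kills $d/du$, so it is not surjective. Each $\Omega_j$ is surjective, because the differential Galois group is $G$. Flatness gives
\begin{equation}\label{MC}
\xi\,\Omega(\eta)-\eta\,\Omega(\xi)-\Omega([\xi,\eta])+[\Omega(\xi),\Omega(\eta)]=0 .
\end{equation}
So the image of $\Omega$ is stable under every $\xi\in\ker\Omega$. Its reduced echelon basis is then killed by all such $\xi$, and hence by $d/du$. The image is therefore $\fh\otimes K$ for a proper subspace $\fh\subset\fg^k$ defined over $C$. By \eqref{MC}, $\fh$ is a subalgebra.

The algebra $\fg$ is simple and has only inner automorphisms. By Goursat's lemma there are $i\neq j$ with $\Omega_i=\Omega_j$, after multiplying $Z_j$ by a constant matrix. Then $h=Z_jZ_i^{-1}$ satisfies
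\[
dh=\Lambda(t_j)h\,dt_j-h\Lambda(t_i)\,dt_i
\]
in the K\"ahler differentials of $K/C$. So $h$ is algebraic over $C(t_i,t_j)$. If $t_i$ and $t_j$ were algebraically independent, $h$ would be an algebraic fundamental solution in the variable $t_j$, which is impossible. Hence $C(t_i,t_j,h)$ is the function field of a curve on which the two pullbacks of $\HH$ are isomorphic. Lemma \ref{nohecke} gives $t_i=t_j$, a contradiction.
\end{proof}

\section{Frobenius matrices on residue discs}

Fix $\Qb\subset\Qb_p\subset C=\CC_p$, with $v(p)=1$ and $\log p=0$. Let $L=\Q_p^{nr}$ and let $W$ be the Weil group of $\Q_p$. An element $\tau\in W$ acts on $\overline\F_p$ as the $p^{\deg\tau}$-th power. We write $W_x$ for the stabilizer of a point $x$.

For $x\in U(\Qb_p)$, let $D_x=D_{pst}(V_{x,p})$ be Fontaine's module. It is an $L$-vector space with a semilinear Frobenius $\varphi$ and a monodromy operator, and $D_x\otimes_L\Qb_p=\HH_x$. Each $\tau\in W$ induces a semilinear map $D_x\to D_{\tau x}$ commuting with $\varphi$. So $\varphi^{-\deg\tau}\tau$ is linear, and it extends to a symplectic similitude
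\[
\varphi_\tau\colon\HH_x\longrightarrow\HH_{\tau x},\qquad\varphi_{\tau\tau'}=\varphi_\tau\varphi_{\tau'} .
\]
These maps need not preserve Hodge flags. For $\tau\in W_x$, the multiplier of $\varphi_\tau$ is $p^{-w\deg\tau}$, and the valuations of its eigenvalues are $-\deg\tau$ times the slopes of $D_x$. Its characteristic polynomial has coefficients in $\Q_p$, since it commutes with $\varphi$.

\begin{lem}\label{isog}
Isogenous simple parameters $x,y$ determine a similitude $g_{x,y}\colon\HH_x\to\HH_y$, well defined up to a scalar. It respects Hodge flags, slope decompositions and monodromy operators. Up to scalars,
\[
g_{y,z}\,g_{x,y}=g_{x,z},\qquad g_{\tau x,\tau y}\,\varphi_\tau=\varphi_\tau\,g_{x,y}.
\]
\end{lem}
\begin{proof}
By Schur's lemma, an isomorphism $V_{x,p}\to V_{y,p}$ equivariant for an open subgroup is unique up to a scalar, and it is a similitude. Uniqueness makes these isomorphisms compatible with composition and with Galois conjugation. Now apply $D_{pst}$.
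\end{proof}

On each residue disc $\Delta$ of $\PP^1$ we use a parameter $s$ with $|s|<1$. On the discs of $0$, $N^{-N}$ and $\infty$ it is defined, up to a root of unity, by
\[
t=s^N,\qquad 1-N^Nt=s^2,\qquad t=s^{-N}
\]
respectively. On every other disc, $s$ is $t$ minus the Teichm\"uller point. We call the discs of $0$ and $N^{-N}$ \emph{cusp discs}. The following is the $p$-adic comparison theorem for our family.

\begin{prop}\label{compare}
For each $\Delta$ there are a symplectic $\varphi$-module $D_\Delta$ over $L$, a nilpotent endomorphism $R$ of $D_\Delta$, and an analytic map $F_\Delta$ from $\{|s|<1\}$ to the flag variety of $D_\Delta$, with the following properties.
\begin{enumerate}
\item $R$ is regular nilpotent on the disc of $0$, has rank one on the conifold disc, and is zero otherwise. In a horizontal frame, the Hodge flag is $\exp(R\log s)F_\Delta(s)$.
\item If $x\in U\cap\Delta$ has parameter $s$, this frame identifies $D_x$ with $D_\Delta$. Up to a fixed sign, the monodromy operator is $v(s)R$.
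\item For the parameters $s$ and $\tau s$, the map $\varphi_\tau\colon D_\Delta\to D_{\tau\Delta}$ depends only on $\deg\tau$. It is the identity in degree zero. Replacing $s$ by another parameter $\zeta s$ of $x$ changes the identification by an automorphism depending only on $\zeta$.
\end{enumerate}
\end{prop}
\begin{proof}
Outside the cusp discs, the family has good reduction over the $s$-disc. We take for $D_\Delta$ the invariant crystalline cohomology of the special fibre. The assertions are then the crystalline comparison theorem and the Berthelot-Ogus isomorphism \cite{BO}; see also \cite[\S3]{LV}.

At each cusp there is a semistable model over $\Z_p[[s]]$. At $t=0$ the equation is $\prod x_i=s\sum x_i^N$, and the Fermat hypersurface is transverse to the coordinate strata. The local equation is thus $z_1\cdots z_j=sz$, with $z$ a unit or a further coordinate. Successively blowing up the components of $\{s=0\}$ gives the model; compare \cite{Qian}. At the conifold the singularities have the form $Q(z)=s^2$ with $Q$ nondegenerate, and we blow them up.

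The relative logarithmic de Rham cohomology of this model is a logarithmic $F$-isocrystal with nilpotent residue. It therefore has a full set of horizontal sections that are polynomials in $\log s$ with coefficients analytic on $|s|<1$. Let $D_\Delta$ be the $L$-span of the $A$-invariant ones, and let $R=-\partial/\partial\log s$. This gives (1).

Let $s_0$ be a value of $s$ in a finite extension with uniformizer $\pi$. Write $s_0=\pi^mf(\pi)$, where $f$ is an invertible power series with unramified integral coefficients. The substitution $s=z^mf(z)$ lifts the model at $s_0$ to a log smooth family over the $z$-disc. By \cite[\S\S4--5]{HK}, Hyodo-Kato cohomology is the space of horizontal sections of this family, and the Hyodo-Kato isomorphism is evaluation at $z=\pi$. Horizontal sections and their Frobenius are compatible with pullback. The semistable comparison theorem, in the form proved in \cite{CK}, now gives (2). Assertion (3) follows because the model is defined over $\Z_p[[s]]$ and $\log\zeta=0$.
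\end{proof}

We also need to vary the residue disc. For $\eta\leq1$ put
\[
\UU_\eta=\{\eta\leq|t|\leq\eta^{-1},\ |1-N^Nt|\geq\eta\}.
\]
The $F$-isocrystal structure of $\HH$ on $\UU_1$ has two standard consequences.
\begin{enumerate}
\item[(F)] Suppose $x\in\UU_1$ and $\deg\tau=j\geq0$. Then $\varphi_\tau^{-1}$ is parallel transport from $\tau x$ to $x^{p^j}$, followed by Dwork's Frobenius matrix $\HH_{x^{p^j}}\to\HH_x$. This matrix is analytic and horizontal on $\UU_1$.
\item[(O)] For each $\rho<1$ and all $\eta$ close enough to $1$, parallel transport is analytic on $\{(t,t'):t\in\UU_\eta,\ |t'-t|\leq\rho\}$.
\end{enumerate}
Here (O) follows from the case $\eta=1$ by continuity of the radius of convergence \cite[Chapter 11]{Kedlaya}.

\section{Unit roots and centralizers}

Now we use the Hasse-Witt invariant to control every residue disc.

\begin{prop}\label{slopes}
Each disc $\Delta$ is of one of the following types, and cusp discs are of type \textup{I}.
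\begin{enumerate}
\item[I.] $D_\Delta$ has slope $0$ with multiplicity one.
\item[II.] $N=5$, and the slopes are $\frac12,\frac12,\frac52,\frac52$.
\item[III.] $N\geq7$, and $\Delta$ is the Fermat disc.
\end{enumerate}
In type \textup{III}, $\varphi_\tau$ is semisimple for $x\in\Delta$ and $\tau\in W_x$. It is not scalar if $\deg\tau\in\{2,3\}$, and it has at least three distinct eigenvalues if $\deg\tau=1$.
\end{prop}
\begin{proof}
The operator $R$ lowers slopes by one. On the disc of $0$ it is regular, so the slopes there are $0,1,\dots,w$.

Suppose $\bar t\neq0,\infty$ and $\HW_p(\bar t)\neq0$. Let $Y$ be $Y_{\bar t}$, with its nodes blown up if it is singular. The blow-up does not change the cohomology of $\OO$. By the Artin-Schreier sequence $H^w_{et}(Y,\Z_p)$ has rank one, so $H^w_{cris}(Y)$ has exactly one unit root. In the nodal case the other strata of the semistable fibre are quadrics, so this unit root survives in the weight spectral sequence \cite{Mokrane}. The non-invariant cohomology has slopes at least $1$, by weak admissibility. Hence $\Delta$ is of type I. For $N\geq7$ this leaves only the Fermat disc.

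On the Fermat disc, the action of $\mu_N$ on $x_1$ splits $D_\Delta$ into lines indexed by $i=1,\dots,N-1$, of Hodge degrees $N-1-i$. Frobenius permutes them through multiplication by $p^{\pm1}$ modulo $N$. The sum over an orbit is a direct summand of the filtered $\varphi$-module of the Fermat hypersurface. Its slope is therefore the average of its Hodge degrees. For $N=5$ we have $p\equiv1\pmod5$, so the disc is of type I.

Let $N\geq7$ and $\tau\in W_x$. Then $\varphi_\tau$ is a monomial matrix with permutation $p^{\pm\deg\tau}$, and so it is semisimple. Suppose it is scalar, with $f=\deg\tau\in\{2,3\}$. Then all slopes are equal, and the orbit of $1$ has $f$ elements with sum $fN/2$. This is impossible for $f=3$ because $N$ is odd, and for $f=2$ because $1+p\neq N$. If $\deg\tau=1$, the permutation has a cycle of length at least two. If there were only two eigenvalues, they would be opposite and $\varphi_{\tau^2}$ would be scalar.

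It remains to treat the zeros of $\HW_{11}$ for $N=5$. Modulo $11$ we have $5^5\equiv1$ and
\[
\mathcal L=\theta^4-t(\theta-2)(\theta-4)(\theta-6)(\theta-8).
\]
This operator kills
\begin{equation}\label{mod11}
y_0=\HW_{11}=1-t+t^2,\qquad y_1=y_0\log t+t^2(5t^2-t-2),
\end{equation}
where $\log t$ is a symbol with $\theta\log t=1$. The zeros of $y_0$ are simple and do not lie in $\F_{11}$; in particular the conifold is not one of them. At such a zero the Wronskian is
\[
y_0\theta y_1-y_1\theta y_0=-t^2(4t-7)\,\theta y_0\neq0 .
\]

By the Jacobian ring description, $\omega,\theta\omega,\theta^2\omega,\theta^3\omega$ form a basis of the invariant de Rham cohomology over $U_{\F_{11}}$, adapted to the Hodge filtration. The $p$-curvature is nilpotent \cite{Katz72}. In this basis its value at $t=0$ is minus the residue of the connection, so it is generically regular nilpotent. Hence there is only one horizontal subbundle of each rank.

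The solutions \eqref{mod11} define a horizontal subbundle of rank two, which must be the rank two step of the conjugate filtration. The nonvanishing of the Wronskian says that it is transverse to $F^2$. By Mazur's description of the two filtrations through Frobenius \cite{Mazur}, the reduction of $p^{-1}\Lambda^2\varphi$ is not nilpotent. So the two smallest slopes have sum $1$. There is no unit root, and both slopes are $\frac12$.
\end{proof}

For $\gamma\in G(C)$, put $d_\pm(\gamma)=\dim\ker(\Ad\gamma\mp1)$ on $\fg$. We apply this notation to similitudes after scaling them into $G$.

\begin{lem}\label{count}
The following bounds hold.
\begin{enumerate}
\item If $\gamma$ has at least two distinct eigenvalues, then $d_+\leq2r^2-3r+4$. If it has an eigenvalue other than $\pm1$, then $d_+\leq2r^2-3r+2$.
\item Suppose $1$ and $-1$ have the same multiplicity. If $\gamma$ has at least three distinct eigenvalues, then $d_+\leq r^2-r+1$. If it has at least four distinct eigenvalues other than $\pm1$, then $d_+\leq r^2-2r+2$.
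\item Always $d_-\leq r^2+r$. If $\gamma^2$ has at least two distinct eigenvalues, then $d_-\leq r^2-r+1$. If some eigenvalue $\lambda$ of $\gamma$ has $\lambda^4\neq1$, then $d_-\leq r^2-r$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\fg$ is the symmetric square of the standard representation, we count unordered pairs of eigenvalues with product $\pm1$. Let $2a_\pm$ be the multiplicity of $\pm1$, and let $m_j$ be the multiplicities of the other reciprocal pairs. Then
\[
d_+\leq a_+(2a_++1)+a_-(2a_-+1)+\sum m_j^2,\qquad a_++a_-+\sum m_j=r .
\]
When $a_+=a_-=a/2$, the bound is $a(a+1)+\sum m_j^2$.

Next suppose that $2a$ eigenvalues equal $\pm\sqrt{-1}$, that $2b$ equal $\pm1$, and that there are $2c$ others. Then
\[
d_-\leq a(a+1)+b^2+c^2/2,\qquad a+b+c=r .
\]
These expressions are convex. Evaluating them at the extreme permitted multiplicities, and rounding down, gives the bounds.
\end{proof}

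\section{Galois conjugates of isogenous pairs}\label{conjugates}

Let $(x_i,y_i)$ be an infinite sequence of isogenous pairs of simple parameters. Assume that $x_i\neq y_i$ and that the finite sets $Wx_i\cup Wy_i$ are pairwise disjoint. We pass to subsequences freely. By Lemma \ref{isog}, if one member of a pair lies in a cusp disc, the other lies in the same disc. We arrange that this happens for all $i$ or for none, and put $\nu=1$ or $\nu=0$ accordingly.

Suppose we are given elements $\tau_{i,1}=1,\tau_{i,2},\dots,\tau_{i,m}$ of $W$. Form a graph whose vertices are the distinct numbers among the $\tau_{i,j}x_i$ and $\tau_{i,j}y_i$, joining $\tau_{i,j}x_i$ to $\tau_{i,j}y_i$ for each $j$. We may assume that the pattern of coincidences does not depend on $i$. Let $k$ be the number of vertices and $n$ the number of edges in a spanning forest. There are $k-n$ components. No vertex is isolated, so
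\begin{equation}\label{k2n}
k\leq2n .
\end{equation}

We say that the sequence $(x_i)$ is \emph{interpolated} if one of the following holds.
\begin{enumerate}
\item[(a)] All $x_i$ lie in one disc $\Delta$, their parameters satisfy $|s_i|\leq\rho$ for a fixed $\rho<1$, and $\deg\tau_{i,j}$ does not depend on $i$.
\item[(b)] The tuples $(\tau_{i,j}x_i)_j$ lie in an affinoid open $\mathcal A\subset U^m$ on which there are horizontal similitudes $\mathrm{pr}_j^*\HH\to\mathrm{pr}_1^*\HH$ taking the values $\varphi_{\tau_{i,j}}^{-1}$ at these tuples.
\end{enumerate}
If both $(x_i)$ and $(y_i)$ satisfy (a), the maps $g_{x_i,y_i}$ are projective similitudes between two fixed spaces. In this case let $\mathcal G$ be their Zariski closure. Otherwise let $\mathcal G=\PGSp_{2r}$. Put $\delta=\dim\mathcal G$.

\begin{prop}\label{key}
If $(x_i)$ and $(y_i)$ are both interpolated, then
\[
\delta>n(r^2-2-\nu).
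\]
\end{prop}
\begin{proof}
If only one sequence satisfies (a), we take it to be $(x_i)$. In case (a), let $\mathcal A$ be the closed polydisc of radius $\rho$, containing the points $(\tau_{i,j}s_i)_j$, and put $P_j=\varphi_{\tau_j}^{-1}F_{\tau_j\Delta}(s_j)$. In case (b), let $P_j$ be the image of the $j$-th Hodge flag in $\mathrm{pr}_1^*\HH$, and put $R=0$. In both cases $P_j\colon\mathcal A\to\BB$ is analytic. Define $\mathcal A'$ and $P'_j$ similarly for $(y_i)$.

Each index $i$ gives a point of $\mathcal A\times\mathcal A'$. By Lemma \ref{isog} and Proposition \ref{compare}, at this point there exist $g\in\mathcal G$ and $c_1,\dots,c_m\in C$ with
\begin{equation}\label{relation}
P'_j=g\exp(c_jR)\,P_j\qquad(1\leq j\leq m).
\end{equation}
If both sequences satisfy (a) in a cusp disc, we have used that $\mathcal G$ normalizes $\exp(CR)$ to combine the two exponential factors.

The existence of $g$ and the $c_j$ is a constructible condition on the flags. The Zariski closure of our infinitely many points in the affinoid $\mathcal A\times\mathcal A'$ has an irreducible component $X$ of positive dimension. The points are dense in $X$, so \eqref{relation} is solvable on a dense Zariski open subset of $X$. The vertices of the graph define $k$ distinct functions $t_1,\dots,t_k$ on $X$. None is constant, by the disjointness assumption. Choose a small analytic arc in this open subset on which the $t_a$ are distinct, nonconstant and take values in $U$.

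Let $Q_1,\dots,Q_k$ be their period flags in horizontal frames along the arc. Each $P_j$ is obtained from the corresponding $Q_a$ by a constant matrix and one further factor. In case (a) this factor lies in $\exp(CR)$. In case (b) it is a matrix independent of $j$, which can be absorbed into $g$. The same holds for $P_j'$. Thus the edge numbered $j$ gives a relation
\[
Q_{a'}=M_j'\,g\exp(c_jR)\,M_j\,Q_a
\]
with constant matrices $M_j$ and $M_j'$.

All the flags are therefore determined by $g$, by one flag for each component, and, when $\nu=1$, by one scalar for each edge of a spanning forest. So they lie in a subvariety of $\BB^k$ of dimension at most $\delta+(k-n)r^2+n\nu$. By Proposition \ref{AS}, this number exceeds $k(r^2-1)$. Hence $\delta>n(r^2-\nu)-k$, and \eqref{k2n} finishes the proof.
\end{proof}

\section{Proofs of the theorems}

We prove Theorem \ref{abelian} under the weaker assumption that the parameters have degree at most $d$ over $\Q_p^{ab}=L(\mu_{p^\infty})$. This condition is stable under $W$.

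Suppose there are infinitely many isogenous pairs. Then either one isogeny class is infinite, or infinitely many classes have at least two elements. In both cases we find a sequence $(x_i,y_i)$ as in Section \ref{conjugates}. If a member of a pair is isogenous to a different $W$-conjugate of itself, we replace the pair by that member and that conjugate. If not, then $\tau x_i=x_i$ forces $\tau y_i=y_i$, and conversely. So we may assume that one of the following holds for all $i$:
\begin{enumerate}
\item[(A)] $y_i\in Wx_i$;
\item[(B)] $y_i\notin Wx_i$ and $W_{x_i}=W_{y_i}$.
\end{enumerate}
In particular $x_i$ and $y_i$ have the same degree and ramification index over $\Q_p$. We will contradict Proposition \ref{key} by choosing the $\tau_{i,j}$ so that
\begin{equation}\label{goal}
\delta\leq n(r^2-2-\nu).
\end{equation}

\subsection{Unbounded local degree}
Assume $[\Q_p(x_i):\Q_p]\to\infty$. Since $\delta\leq\dim G$ and $r^2-3\geq1$, it suffices to interpolate both sequences with $k\geq2\dim G$.

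First suppose the ramification indices are at most $e$, so that the residue degrees tend to infinity. Fix $\sigma\in W$ of degree one and use the elements $\sigma^j$ with $0\leq j<2\dim G$. The points $\sigma^jx_i$ are distinct for large $i$. If $x_i\in\UU_1$, then
\[
|\sigma^jx_i-x_i^{p^j}|\leq|p|^{1/e},
\]
and (b) follows from (F) and (O). Otherwise we may assume that the $x_i$ lie in one of the three special discs. There $|s_i|\leq|p|^{1/(Ne)}$, so (a) holds. The same argument applies to $(y_i)$.

Now suppose the ramification indices tend to infinity. Let $s,s'$ be parameters of $x_i,y_i$. Since the residue field of $L$ is infinite, there is a unit $c\in L$ such that $z=s+cs'$ satisfies
\[
|\tau z-z|=\max(|\tau s-s|,|\tau s'-s'|)
\]
for all $\tau$ in the inertia group. In particular $L(z)=L(s,s')$. The minimal polynomial $f$ of $z$ over $L(\mu_{p^\infty})$ is integral, of degree at most $d'=(Nd)^2$. Let $a$ be least such that $f$ is defined over $L(\mu_{p^a})$. Then $a\to\infty$ with $i$.

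Fix $h\geq1$ and take $a>h$. The cyclic group $\Gal(L(\mu_{p^a})/L(\mu_{p^{a-h}}))$ gives $p^h$ distinct conjugates of $f$, all congruent to $f$ modulo $\zeta_{p^h}-1$. Each has a root within
\[
\rho=|\zeta_{p^h}-1|^{1/d'}<1
\]
of $z$. We thus obtain $p^h$ inertia elements $\tau_{i,j}$ giving distinct conjugates of $(s,s')$ within distance $\rho$. The graph has $k^2\geq p^h/N^2$, so $k\geq2\dim G$ for a suitable fixed $h$.

Choose $\eta<1$ close to $1$. If $x_i\notin\UU_\eta$ for infinitely many $i$, we get (a). Otherwise $|\tau_{i,j}x_i-x_i|\leq\rho\eta^{-2}$, and the horizontal frame of Proposition \ref{compare} is analytic on the disc of radius $\rho$ around $s$. By part (3) of that proposition, $\varphi_{\tau_{i,j}}$ is parallel transport. So (O) gives (b). The same argument applies to $(y_i)$.

\subsection{Bounded local degree}
The field $\Q_p$ has finitely many extensions of each degree. After passing to a subsequence, the following data are independent of $i$: the two residue discs, the stabilizers $W_x$ and $W_y$, and the roots of unity by which these stabilizers move the parameters. The projective representations of $W_x$ and $W_y$ are then independent of $i$ as well. Take the $\tau_{i,j}$ to be fixed representatives of $W/(W_x\cap W_y)$. Both sequences satisfy (a).

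In case (B) the graph is a union of $n=[\Q_p(x_i):\Q_p]$ disjoint edges. The maps $g_{x_i,y_i}$ intertwine two fixed projective representations of $W_x$. Hence
\begin{equation}\label{plus}
\delta\leq\dim\fg^{W_x}\leq d_+(\varphi_\tau)\qquad\text{for every }\tau\in W_x .
\end{equation}

In case (A) we may write $y_i=\tau_0x_i$ with $\tau_0$ fixed, and use $\tau_0s_i$ as the parameter of $y_i$. Let $\Gamma$ be the group generated by $W_x$ and $\tau_0$. Put $b=[\Gamma:W_x]\geq2$ and $c=[W:\Gamma]$. The graph has $c$ components with $b$ vertices each, so $n=c(b-1)$. By Lemma \ref{isog},
\[
\chi_i(\tau)=g_{\tau x_i,x_i}\,\varphi_\tau
\]
is a projective representation of $\Gamma$ extending the fixed one of $W_x$. It determines $g_{x_i,y_i}$.

Such extensions form an algebraic variety. Its tangent vectors at $\chi_i$ are cocycles of $\Gamma$ in $\fg$ that vanish on $W_x$. Restriction to a subgroup of finite index is injective on $H^1$, so these cocycles are coboundaries of elements of $\fg^{W_x}$. The tangent space thus has dimension at most $\dim\fg^{W_x}/\fg^\Gamma$. In particular \eqref{plus} holds again. If $b=2$, then $\Gamma$ acts on $\fg^{W_x}$ through an involution, and we also get
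\begin{equation}\label{minus}
\delta\leq\max_i d_-(\chi_i(\tau))\qquad\text{for every }\tau\in\Gamma\setminus W_x .
\end{equation}
In this situation $\chi_i(\tau)^2=\varphi_{\tau^2}$ up to a scalar.

When $n=1$, either (A) holds with $(b,c)=(2,1)$, or (B) holds with $x_i\in\Q_p$. In the second case let $\sigma\in W$ have degree one. The characteristic polynomial of $\varphi_\sigma$ is defined over $\Q_p$, while $p^{w/2}\notin\Q_p$. So $1$ and $-1$ have the same multiplicity for $p^{w/2}\varphi_\sigma\in G$, and Lemma \ref{count}(2) is available.

We now check \eqref{goal} according to the type of the disc of $x_i$. The case $(r,\nu)=(2,1)$ is postponed to Section \ref{cusps}, so here $r\geq2+\nu$.

\smallskip\noindent\emph{Types \textup{I} and \textup{II}.} The slopes are not all equal.
\begin{itemize}
\item If $n\geq2$, apply \eqref{plus} with $\deg\tau\neq0$. Lemma \ref{count}(1) gives $\delta\leq2r^2-3r+2\leq2(r^2-2-\nu)$.
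\item If $n=1$ in case (A), apply \eqref{minus} with $\deg\tau\neq0$. After scaling into $G$, $\chi_i(\tau)$ has an eigenvalue that is not a unit. So $\delta\leq r^2-r\leq r^2-2-\nu$.
\item If $n=1$ in case (B), with $r\geq3$ and $\nu=0$, there are at least three distinct slopes. So $\delta\leq r^2-r+1\leq r^2-2$.
\item If $n=1$ in case (B) with $\nu=1$, two slopes differ by one. There are then at least four distinct slopes other than $w/2$. So $\delta\leq r^2-2r+2\leq r^2-3$.
\item If $n=1$ in case (B) with $r=2$, any repeated slope has multiplicity two and denominator two. It gives an irreducible quadratic factor over $\Q_p$. So $\varphi_\sigma$ has four distinct eigenvalues, and $\delta\leq2=r^2-2$.
\end{itemize}

\smallskip\noindent\emph{Type \textup{III}.} Here $r\geq3$ and $\nu=0$. We use the last assertion of Proposition \ref{slopes}.
\begin{itemize}
\item If $n\geq3$, then $\delta\leq2r^2+r\leq3(r^2-2)$.
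\item If $n=2$ in case (B), or if $(b,c)=(3,1)$, then $W_x$ contains an element of degree $2$ or $3$ respectively. So $\delta\leq2r^2-3r+4\leq2(r^2-2)$.
\item If $(b,c)=(2,2)$, then \eqref{minus} gives $\delta\leq r^2+r\leq2(r^2-2)$.
\item If $n=1$, use an element of degree one in \eqref{plus} or \eqref{minus}. In case (A) it can be chosen outside $W_x$, since such elements generate $W$. Parts (2) and (3) of Lemma \ref{count} give $\delta\leq r^2-r+1\leq r^2-2$.
\end{itemize}

\subsection{The cusps of the quintic}\label{cusps}
Let $N=5$ and let $\Delta$ be a cusp disc. We must show $\delta\leq n$. Since there is a unit root and $R\neq0$, the slopes are $0,1,2,3$. Choose a symplectic basis $e_0,\dots,e_3$ of $D_\Delta\otimes C$ with $e_j$ of slope $j$. Every $g_{x_i,y_i}$ has the form
\[
g=\operatorname{diag}(\alpha^{-1},\beta^{-1},\beta,\alpha).
\]
So $\delta\leq2$, which settles $n\geq2$. On the disc of $0$, $g$ also preserves the line spanned by the regular nilpotent $R$, so $\delta\leq1$.

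On the conifold disc, $R$ sends $e_2$ to a multiple of $e_1$ and kills the other basis vectors. Compatibility with the monodromy operators gives $\beta^2=v(s)/v(s')$. It is enough to show that this ratio is constant on a subsequence, for then $\delta\leq1$. In case (A) it equals $1$. There remains case (B) with $x_i,y_i\in\Q_{11}$.

Use the coordinate $u=\log(5^5t)$. Our pairs give $u_i,u_i'\in11\Z_{11}\setminus\{0\}$, and $\beta^2=v(u_i)/v(u'_i)$. The Picard-Fuchs equation becomes
\begin{equation}\label{conifold}
(1-e^{-u})y''''+2y'''+\tfrac75y''+\tfrac25y'+\tfrac{24}{625}y=0 .
\end{equation}
Write $\omega=\sum\omega_je_j$. Then $\omega_0,\omega_2,\omega_3$ form a basis of the solutions analytic on the conifold disc, and $\omega_2$ is proportional to the coefficient of $\log u$ in $\omega_1$. A power series solution is determined by its first three coefficients. Substitution in \eqref{conifold} shows that, up to scalars,
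\[
\omega_2=u-\tfrac15u^2+\cdots,
\]
and that the solution vanishing to order two is $u^2-\frac7{30}u^3+\cdots$.

The function $\omega_3$ has no zero on the punctured disc. Indeed, at a zero the slope zero line would lie in $F^1$, contrary to weak admissibility. So, after scaling, $\omega_3$ is $(1-5^5t)^j$ times an invertible integral power series in $1-5^5t$, with $j\leq2$. Its reduction solves $\mathcal L$ modulo $11$. Since the $p$-curvature has a one-dimensional kernel, this reduction is $y_0$ times a series in $(1-t)^{11}$. Hence $j=0$, and by \eqref{mod11}
\[
\omega_3=1+\lambda u+\cdots,\qquad\lambda\equiv(\theta y_0/y_0)(1)=1 .
\]

Suppose the first three coefficients of a power series solution are integral. Differentiating \eqref{conifold} at $0$ shows that $(m-1)!\,y^{(m)}(0)$ is integral for all $m\geq1$. The $m$-th coefficient is thus integral for $m\leq10$, and always has valuation at least $-m/5$. So for $v(u)\geq1$, each of the three expansions above holds with a relative error of valuation at least $2v(u)$. The same bound holds after applying $u\,d/du$ to the error.

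Consider
\[
I=\frac{(\log(\omega_2/\omega_3))'}{(\log(\omega_0/\omega_3))'},
\qquad
J=\frac{\omega_2^2}{\omega_0\omega_3}.
\]
Since $F^2$ is spanned by $\omega$ and $\omega'$, both are rational functions of the Hodge flag. From the form of $g$,
\begin{equation}\label{IJ}
I(u_i')=I(u_i),\qquad J(u_i')=\beta^2J(u_i)
\end{equation}
whenever the right sides are defined. The function $I$ is not constant, because the period map has Zariski dense image.

If $\omega_0$ vanishes to order two at $0$, then
\[
(\log J)'\equiv-\tfrac25+\tfrac7{30}-1=-\tfrac76,\qquad
u\,(\log(\omega_0/\omega_3))'\equiv2
\]
modulo the maximal ideal. Both are units. So $2I-1=(\log J)'/(\log(\omega_0/\omega_3))'$ has valuation $v(u)$, and \eqref{IJ} gives $v(u_i)=v(u_i')$.

Otherwise $J(0)=0$. By compactness we may assume that $u_i$ and $u_i'$ converge. If both limits are nonzero, the ratio of valuations is eventually constant. If both are zero, then $v(u_i)=v(u_i')$ for large $i$, since $I$ is meromorphic and nonconstant near $0$. Finally, suppose $u_i\to0$ and $u'_i\to u_\infty\neq0$. Then $v(J(u_i))\geq v(u_i)-O(1)$, whereas $v(\beta^2)=O(\log v(u_i))$. So $J(u_i')\to0$ and $\omega_2(u_\infty)=0$. This contradicts the expansion of $\omega_2$. The remaining case is symmetric. This completes the proof of Theorem \ref{abelian}.\qed

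\subsection{Zeta functions and Galois images}
We use the following theorem of Cadoret and Tamagawa \cite[Theorem 1.1]{CT}. Take an $\ell$-adic local system on a smooth curve over a number field, and assume that its geometric monodromy group has perfect Lie algebra. Then at all but finitely many closed points of degree at most $d$, the Galois image is open in the arithmetic monodromy group. For our family, it follows that all but finitely many $t$ of degree at most $d$ have open image in $\GSp_{2r}(\Q_\ell)$. Taking $\ell=p$, all but finitely many are simple.

\begin{proof}[Proof of Theorem \ref{main}]
There are finitely many pairs in which neither member is simple, so assume that $t$ is simple. By the Lefschetz trace formula and the Chebotarev density theorem, the middle cohomologies of $Y_t$ and $Y_{t'}$ have the same semisimplification over a number field. So $V_{t,p}$ is a constituent of $H^w(Y_{t',\Qb},\Q_p)$. It has Hodge-Tate weight $0$, which does not occur outside $V_{t',p}$. Comparing dimensions gives $V_{t,p}\cong V_{t',p}$. Hence $t'$ is simple and isogenous to $t$, and Theorem \ref{abelian} applies.
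\end{proof}

\begin{proof}[Proof of Corollary \ref{open}]
Let $\Sigma$ consist of the points of degree at most $d$ that are not simple, or have non-open $\ell$-adic image, or are isogenous to another point of degree at most $d$. This set is finite. Let $\fh$ be the Lie algebra of the Galois image on $\bigoplus_jV_{t_j,\ell}$. Then $[\fh,\fh]\subset\fg^m$ surjects onto each factor.

If this inclusion is proper, Goursat's lemma shows that the projection to some two factors is the graph of an automorphism, which is inner over $\Qb_\ell$. The Galois image normalizes this graph, so the two representations differ by a character. Their multipliers agree, so the character is quadratic and the two points are isogenous. This is excluded. Hence $\fh\supset\fg^m$. The common multiplier is a nonzero power of the cyclotomic character, so the image is open.
\end{proof}

\end{document}
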